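\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}

\def \remark {\medskip\noindent {\bf Remark.}\ \ }
\def \R {\mathbb{R}}
\def \E {\mathbb{E}}
\def \T {\mathbb{T}}
\def \a {\alpha}
\def \b {\beta}
\def \e {\varepsilon}
\def \d {\delta}
\def \D {\Delta}
\def \l {\lambda}
\def \s {\sigma}
\def \HS {{\rm HS}}
\def \id {{\it id}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\im}{Im}

\begin{document}
\title{Optimal Coordinate Approximation of Linear Operators in $l_2^N$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $u$ be a norm one operator in $l_2^N$ and $h=\|u\|_\HS^2$.
We determine how well $uu^*$ can be approximated by $u\D u^*$, where
$\D$ is diagonal of rank at most $n$. For $n>h$ the error is at most
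$2\sqrt{hn}/(h+n)$, and this is best possible for every value of the
ratio $n/h$. The optimal leading term $2\sqrt{h/n}$ is attained even if
the nonzero entries of $\D$ are prescribed, up to one parameter, by the
norms $\|ue_j\|$. This follows from a dimension free rounding theorem with
a sharp leading constant. As applications, we obtain the optimal order
of both constants in two-sided restricted invertibility, the
asymptotically optimal constant in Weaver's partition problem, and the
Bilu-Linial bound for signings of graphs up to a lower order term.
\end{abstract}

\maketitle

\section{Introduction}

An operator in a Hilbert space can be approximated by an operator of
small rank, with an error controlled by its Hilbert-Schmidt norm.
How much is lost if the approximation has to respect a given coordinate
structure?

Let $u$ be a norm one operator in $l_2^N$, and $h=\|u\|_\HS^2$.
R.~Vershynin (\cite{V} Theorem 1.2), using an argument of M.~Rudelson,
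found for every $n>1$ a diagonal operator $\D$ with $\rank\D\le n$ and
\begin{equation} \label{old}
  \|u(\D-\id)u^*\| \le C\sqrt{\log n}\cdot\sqrt{h/n}.
\end{equation}
His operator has a special form. For a parameter $K>0$ and a random set
$\s$, its diagonal entries are
\begin{equation} \label{weights}
  \D(j)=\max\Big(1,\frac{1}{K\|ue_j\|^2}\Big)\ \ \text{for } j\in\s,
  \qquad \D(j)=0\ \ \text{for } j\notin\s.
\end{equation}

The later history is as follows. When $uu^*$ is a projection,
J.~Batson, D.~Spielman and N.~Srivastava \cite{BSS} obtained the error
$2\sqrt{hn}/(h+n)$, with entries chosen adaptively.
M.~Cohen, J.~Nelson and D.~Woodruff \cite{CNW} extended their method and
removed the logarithm from \eqref{old} for all $u$; see \cite{CDKU} for
related estimates with explicit constants.
O.~Friedland and P.~Youssef \cite{FY} obtained the order $\sqrt{h/n}$
with weights proportional to $\|ue_j\|^{-2}$, repetitions allowed, from
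the solution of the Kadison-Singer problem \cite{MSS}.
In the other direction, N.~Srivastava and L.~Trevisan \cite{ST} showed
that the leading constant of \cite{BSS} is optimal in an online game,
where an adversary changes the vectors after each choice.

Our first result gives the best estimate in \eqref{old} that depends
only on $n/h$. We may assume $n>h$, since for $n<h$ and a projection $u$
nothing is better than $\D=0$.

\begin{theorem} \label{sharp}
  (i) Let $u$ be a norm one operator in $l_2^N$ and $h=\|u\|_\HS^2$.
  For every integer $n>h$ there is a diagonal operator $\D\ge0$ with
  $\rank\D\le n$ and
  \begin{equation} \label{best}
    \|u(\D-\id)u^*\| \le \frac{2\sqrt{hn}}{h+n}.
  \end{equation}

  (ii) Let $d>1$ and $0<\e<2\sqrt d/(1+d)$. For every large enough integer
  $h$ there is an orthogonal projection $u$ of rank $h$ in some $l_2^N$
  such that $\|u(\D-\id)u^*\|>\e$ for every diagonal operator $\D$ with
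  $\rank\D\le dh$.
\end{theorem}

Part (i) is the method of \cite{BSS}, \cite{CNW} with the right choice
of parameters. Part (ii) shows in particular that the theorem of
\cite{BSS} on sums of rank one operators is optimal for every $d$, even
if all the vectors are known in advance and negative weights are allowed.

The adaptive entries are essential to the method of \cite{BSS}: they are
what reconciles the two ends of the spectrum. Our second result is that,
to first order, they give no advantage over \eqref{weights}.

\begin{theorem} \label{prescribed}
  Let $u$ be a norm one operator in $l_2^N$ and $h=\|u\|_\HS^2$.
  For every $n\ge1$ there are $K>0$ and a set $\s$ of at most $n$ indices
  with $ue_j\ne0$ such that the operator \eqref{weights} satisfies
  $$
  \|u(\D-\id)u^*\| \le 2\sqrt{\frac hn}+C\Big(\frac hn\Big)^{2/3}.
  $$
\end{theorem}

Here $C$ is an absolute constant, and the factor $2$ is optimal by
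Theorem \ref{sharp}. If the norms $\|ue_j\|$ are equal, then $\D$ is a
multiple of a coordinate projection.

Theorem \ref{prescribed} comes from a general result on rounding.
We write $|A|=(A^2)^{1/2}$.

\begin{theorem} \label{rounding}
  Let $A_1,\dots,A_N$ be self-adjoint matrices of rank at most $k$, and
  let $p_1,\dots,p_N\in[0,1]$. Put
  $$
  M=\max_j\|A_j\|,\qquad
  v=\Big\|\sum_j p_j(1-p_j)\,\|A_j\|\,|A_j|\Big\|^{1/2}.
  $$
  Then there are $\d_1,\dots,\d_N\in\{0,1\}$ such that
  $$
  \Big\|\sum_j(\d_j-p_j)A_j\Big\| \le 2v+C(k)\,v^{2/3}M^{1/3}.
  $$
\end{theorem}

For $k=1$ the number $v^2$ is the usual matrix variance. In this case
R.~Kyng, K.~Luh and Z.~Song \cite{KLS} proved the bound $4v$, and
J.~Xie, Z.~Xu and Z.~Zhu \cite{XXZ} the bound $3v$. For halving a tight
frame of short vectors, the leading constant in \cite{MSS} is $2\sqrt2$.
Theorem \ref{rounding} improves on these when $M/v$ is small, and its
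constant $2$ cannot be lowered.

The same theorem applies to restricted invertibility. By \cite{V}
Theorem 1.3, some $(1-\e)h$ of the vectors $ue_j/\|ue_j\|$ are
$C(\e)$-equivalent to an orthonormal basis. The best two-sided estimate
we know of is due to P.~Youssef \cite{Y}, whose lower and upper constants
have orders $\e$ and $1/\e$. We make the upper constant absolute, which
gives the optimal order $1/\e$ for $C(\e)$.

\begin{theorem} \label{rip}
  Let $u$ be a norm one operator in $l_2^N$ and $h=\|u\|_\HS^2$.
  For every integer $1\le n\le h-1$ there is a set $\s$ of $n$ indices
  such that for all scalars $a_j$
  $$
  c\Big(1-\frac nh\Big)\Big(\sum_{j\in\s}|a_j|^2\Big)^{1/2}
  \le \Big\|\sum_{j\in\s}a_j\frac{ue_j}{\|ue_j\|}\Big\|
  \le C\Big(\sum_{j\in\s}|a_j|^2\Big)^{1/2},
  $$
  where $c,C>0$ are absolute constants.
\end{theorem}

Theorem \ref{rounding} is proved in Section \ref{s:round},
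Theorems \ref{sharp} and \ref{prescribed} in Section \ref{s:appr}, and
Theorem \ref{rip} in Section \ref{s:iso}. In the Appendix we apply
Theorem \ref{rounding} to Weaver's problem, and show that every graph of
maximum degree $d$ has a signing of norm $(2+o(1))\sqrt d$.
Scalars are real unless stated otherwise, and inequalities between
symmetric matrices refer to their quadratic forms.

\section{Rounding of Selectors} \label{s:round}

\subsection{Partial rounding}

We first move the point $(p_j)$ to a point $(q_j)$ that may still be
fractional, while saving a positive term which will pay for rounding it
later. Put $\phi(t)=t(1-t)$.

\begin{lemma} \label{partial}
  Let $A_j,B_j$, $j\le N$, be symmetric matrices with
  $-B_j\le A_j\le B_j$ and $\rank B_j\le k$. Let $0<\e\le1$, $\l>0$,
  $z>0$, and
  $$
  \theta=\frac{\e}{30k^2\sqrt{1+\l}}.
  $$
  Then for every $p\in[0,1]^N$ there is $q\in[0,1]^N$ such that
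  \begin{multline} \label{eqpartial}
    \sum_j(q_j-p_j)A_j+\l\theta\sum_j\phi(q_j)B_j \\
    \le \frac1z\,\id+(1+2\e)z\sum_j\phi(p_j)\big(A_j^2+\l(\tr B_j)B_j\big).
  \end{multline}
\end{lemma}

The function $\Psi_J$ in the proof is modeled on F.~Lehner's formula for
the norm of a free semicircular sum \cite{Le}. Such potentials, with
concave weights on the unrounded coordinates, were applied to the
Kadison-Singer problem by E.~Ezeunala and H.~Jiang \cite{EJ} and by
T.~Kathuria \cite{Ka}. A.~Jadbabaie, A.~Saberi and S.~Sra \cite{JSS} use
the maps $X\mapsto\tr(B_jX)B_j$ to treat higher ranks, together with a
completion of squares and an averaging over directions; their constant
is $3.37$. We reach the constant $2$ by two changes. A coordinate is set
aside, unrounded, as soon as $\tr(B_jZ)$ reaches the small level $\theta$.
For the remaining coordinates, we then use a dimension count that loses
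nothing to first order.

\begin{proof}[\bf Proof of Lemma \ref{partial}]
We may assume that all $B_j\ne0$. Define
$$
c(t)=\phi(t)+\e\big(1-t^{3/2}-(1-t)^{3/2}\big),\qquad
\Phi_j(X)=A_jXA_j+\l\tr(B_jX)B_j.
$$
The factor multiplying $\e$ equals
$\phi(t)\big(\frac1{1+\sqrt t}+\frac1{1+\sqrt{1-t}}\big)$. From this and
by differentiation, we have on $(0,1)$
\begin{equation} \label{c}
  \phi\le c\le(1+2\e)\phi,\qquad |c'|\le\frac52,\qquad
  -\frac{c''}2\ge1+\frac{3\e}{8\sqrt\phi}.
\end{equation}
The maps $\Phi_j$ preserve positivity and are self-adjoint for the trace
inner product. The range of $A_j$ lies in that of $B_j$, so the range of
$\Phi_j$ has dimension at most $k^2$.

\smallskip\noindent{\em Step 1. An extremal configuration.}
Let $W$ be any matrix strictly larger than the right side of
\eqref{eqpartial}. By compactness, it suffices to find $q$ for which the
left side is at most $W$. For $J\subset\{1,\dots,N\}$, $q\in[0,1]^N$ and
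a matrix $Z>0$ put
$$
\Psi_J(q,Z)=Z^{-1}+\sum_j(q_j-p_j)A_j+\sum_{j\in J}c(q_j)\Phi_j(Z)
  +\l\theta\sum_{j\notin J}c(q_j)B_j.
$$
Call $J$ admissible if $\Psi_J(q,Z)<W$ for some $(q,Z)$. The full set is
admissible: take $q=p$ and $Z=z\,\id$. If the empty set is admissible, we
are done. So let $J$ be a minimal admissible set, and suppose that
$J\ne\emptyset$.

On the set where $\Psi_J<W$, consider the function
\begin{equation} \label{objective}
  \tr Z-\log\det\big(W-\Psi_J(q,Z)\big).
\end{equation}
On this set $Z^{-1}$ and $W-\Psi_J$ are bounded. On a sublevel set of
\eqref{objective}, also $Z$ and $(W-\Psi_J)^{-1}$ are bounded. Hence the
minimum is attained at some $(q,Z)$. For every $j\in J$ we have
\begin{equation} \label{light}
  0<q_j<1\quad\text{and}\quad\tr(B_jZ)<\theta.
\end{equation}
Indeed, otherwise $c(q_j)\Phi_j(Z)\ge\l\theta c(q_j)B_j$, and
$J\setminus\{j\}$ would be admissible.

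Multiply all $A_j$, $B_j$ and $W$ on both sides by $Z^{1/2}$, and the
matrix variable on both sides by $Z^{-1/2}$. This preserves the
assumptions on $A_j,B_j$, the form of $\Psi_J$, and \eqref{light}. So we
may assume that the minimum is attained at $(q,\id)$, with $\tr Z$ in
\eqref{objective} replaced by $\tr(DZ)$ for some $D>0$.

From now on $j$ runs over $J$. Write $\phi_j,c_j,c_j',c_j''$ for the
values at $q_j$, and put
$$
Y=\big(W-\Psi_J(q,\id)\big)^{-1},\qquad Y_j=\Phi_j(Y),\qquad
\tau_j=\tr Y_j>0,
$$
$$
s=\frac{\e}{30k^2},\qquad g_j=\frac{3\e}{8\sqrt{\phi_j}},\qquad
b_j=\frac{(c_j')^2}{4c_j}.
$$
For symmetric $X$ let $\|X\|_Y=(\tr YX^2)^{1/2}$. By \eqref{light} and the
definition of $\tau_j$,
\begin{equation} \label{small}
  \|A_j\|\le s,\qquad\|\Phi_j(\id)\|\le s^2,\qquad\|A_j\|_Y^2\le\tau_j.
\end{equation}
Expanding $B_j$ into rank one terms, we can write
$\Phi_j(X)=R(X\oplus\dots\oplus X)R^*$ with $RR^*=\Phi_j(\id)$. This
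gives Kadison's inequality $\Phi_j(X)^2\le s^2\Phi_j(X^2)$, and so
\begin{equation} \label{kadison}
  \|\Phi_j(X)\|_Y^2\le s^2\tr(Y_jX^2).
\end{equation}

\smallskip\noindent{\em Step 2. Conditions for a minimum.}
Let $E$ be the space of pairs $(F,y)$, where $F$ is a symmetric matrix
and $y\in\R^J$. Along the curve $\big(q+ty,\,(\id-tF)^{-1}\big)$ the
increment of $\Psi_J$ is $t\Psi'+t^2\Psi''+O(t^3)$, where
\begin{align*}
  \Psi' &=-F+\sum_j\big(y_jA_j+c_j'y_j\Phi_j(\id)+c_j\Phi_j(F)\big),\\
  \Psi''&=\sum_j\big(\tfrac12c_j''y_j^2\Phi_j(\id)+c_j'y_j\Phi_j(F)
           +c_j\Phi_j(F^2)\big).
\end{align*}
The first derivative $\tr(DF)+\tr(Y\Psi')$ of the minimized function
vanishes. Taking $y=0$ we get
\begin{equation} \label{first}
  Y=D+\sum_jc_jY_j.
\end{equation}
Let $V\subset E$ be the subspace on which $\Psi'=0$. Counting equations,
\begin{equation} \label{dim}
  \dim V\ge|J|.
\end{equation}
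On $V$ the second order condition reads $\tr(DF^2)+\tr(Y\Psi'')\ge0$.
To complete the squares in it, put $F_j=F+\frac{c_j'y_j}{2c_j}\id$ and
define a positive semidefinite form on $E$ by
\begin{align}
  Q(F,y)&=\tr(DF^2)+\sum_jc_j\tr(Y_jF_j^2) \label{Q1}\\
        &=\|F\|_Y^2+\sum_j\big(c_j'y_j\tr(Y_jF)+b_j\tau_jy_j^2\big).
        \label{Q2}
\end{align}
The two expressions agree by \eqref{first}. The second order condition
and \eqref{c} now give
\begin{equation} \label{second}
  Q(F,y)\ge\sum_j(1+g_j+b_j)\tau_jy_j^2\qquad\text{for }(F,y)\in V.
\end{equation}
By \eqref{Q1} and \eqref{second}, $Q$ is positive definite on $V$. So
there is a $Q$-orthogonal projection $\Pi:E\to V$, and it does not
increase $Q$.

\smallskip\noindent{\em Step 3. The dimension count.}
Put
$$
\tilde A_j=A_j+\tfrac12c_j'\Phi_j(\id),\qquad
w_j=(\tilde A_j,e_j),\qquad T_j(F,y)=\big(c_j\Phi_j(F_j),0\big).
$$
The equation $\Psi'=0$ says that
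$(F,y)=\sum_j\big(y_jw_j+T_j(F,y)\big)$. Applying $\Pi$, we obtain a
decomposition of the identity of $V$. Its trace is
\begin{equation} \label{trace}
  \dim V=\sum_j\Big(y_j(\Pi w_j)+\tr\big(\Pi T_j|_V\big)\Big),
\end{equation}
where $y_j(\cdot)$ is the coordinate functional. We claim that every
summand is less than $1$.

By \eqref{c}, \eqref{small} and \eqref{kadison} with $X=\id$,
$$
\|\tilde A_j\|_Y\le(1+\tfrac54s)\sqrt{\tau_j},\qquad
\|\tilde A_j\|\le s(1+\tfrac54s).
$$
So \eqref{Q2} gives
$$
Q(w_j)\le\big((1+\tfrac54s)^2+\tfrac52s(1+\tfrac54s)+b_j\big)\tau_j
  \le(1+6s+b_j)\tau_j.
$$
Since $\phi_j\le\frac14$, we have $6s\le g_j/3$ and
$1+g_j+b_j\le(\frac14+\frac3{16}+\frac{25}{16})/\phi_j=2/\phi_j$.
Applying \eqref{second} to $\Pi w_j$, we get
$$
|y_j(\Pi w_j)|^2\le\frac{1+6s+b_j}{1+g_j+b_j}
  \le1-\frac{g_j\phi_j}3=1-\frac{\e\sqrt{\phi_j}}8.
$$
Hence $|y_j(\Pi w_j)|\le1-\e\sqrt{\phi_j}/16$.

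Next, by \eqref{Q2}, \eqref{kadison} and \eqref{Q1},
$$
Q\big(T_j(F,y)\big)=c_j^2\|\Phi_j(F_j)\|_Y^2
  \le c_j^2s^2\tr(Y_jF_j^2)\le c_js^2\,Q(F,y).
$$
Thus $\Pi T_j$ has norm at most $s\sqrt{c_j}$ in the Euclidean space
$(V,Q)$. Its rank is at most $k^2$, so
$$
\big|\tr(\Pi T_j|_V)\big|\le k^2s\sqrt{c_j}
  \le\frac{\sqrt3}{30}\,\e\sqrt{\phi_j}<\frac{\e\sqrt{\phi_j}}{16}.
$$
This proves the claim. Then \eqref{trace} gives $\dim V<|J|$, contrary
to \eqref{dim}.
\end{proof}

\subsection{Complete rounding}

\begin{proof}[\bf Proof of Theorem \ref{rounding}]
Regard complex matrices as real ones of twice the size, and replace
$A_j$ by $A_j\oplus(-A_j)$. This preserves $v$ and $M$ and multiplies the
ranks by at most $4$. So it suffices to bound the largest eigenvalue of
$\sum(\d_j-p_j)A_j$ for real matrices. We may assume $v>0$.
We use Lemma \ref{partial} twice, with $B_j=|A_j|$. Note that
$$
A_j^2+\l(\tr B_j)B_j\le(1+k\l)\|A_j\|B_j.
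$$

First take $\e=1$ and $\l=\l(k)$ so large that $\l\theta\ge2$. Let $\d_j$
be an integer nearest to $q_j$. Then $|\d_j-q_j|\le2\phi(q_j)$, so that
$(\d_j-q_j)A_j\le2\phi(q_j)B_j$. We conclude that for every
$p\in[0,1]^N$ and $z>0$ there are $\d_j\in\{0,1\}$ with
\begin{equation} \label{crude}
  \sum_j(\d_j-p_j)A_j\le\frac1z\,\id+C_1z\sum_j\phi(p_j)\|A_j\|B_j,
\end{equation}
where $C_1=C_1(k)$. With $z=1/v$ this proves the theorem when $M\ge v$.

If $M<v$, apply the lemma with $\e=\l=(M/v)^{1/3}$ and $z=1/v$. Then
$\l\theta\ge\kappa:=\e^2/(43k^2)$, and we obtain $q$ such that
$$
\sum_j(q_j-p_j)A_j+\kappa\sum_j\phi(q_j)B_j\le(2+5k\e)v\cdot\id.
$$
Now use \eqref{crude} with $q$ in place of $p$ and $z=\kappa/(C_1M)$:
$$
\sum_j(\d_j-q_j)A_j\le\frac{C_1M}\kappa\,\id+\kappa\sum_j\phi(q_j)B_j.
$$
Add the two inequalities. Since $\e v=M/\e^2=v^{2/3}M^{1/3}$, the theorem
follows.
\end{proof}

\section{Optimal Approximation on Coordinate Subspaces} \label{s:appr}

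Throughout this section $x_j=ue_j$, and
$\Sigma=uu^*=\sum_jx_j\otimes x_j$. Thus $0\le\Sigma\le\id$ and
$\tr\Sigma=h\ge1$.

\subsection{Prescribed entries}

\begin{proof}[\bf Proof of Theorem \ref{prescribed}]
Let $K\ge1$ and $p_j=\min(1,K\|x_j\|^2)$. If $p_j\in\{0,1\}$, put
$\d_j=p_j$. For the other indices consider the operators
$$
A_j=\Big(\frac1{p_j}\,x_j\otimes x_j\Big)\oplus\frac1{Kh}
\qquad\text{on } l_2^N\oplus\R.
$$
The last coordinate will count the selected indices. We have
$\rank A_j=2$, $\|A_j\|=1/K$ and $\sum p_jA_j\le\id$, so that
$v^2\le1/K$. Theorem \ref{rounding} provides $\d_j\in\{0,1\}$ with
$$
\Big\|\sum(\d_j-p_j)A_j\Big\|\le\rho:=2K^{-1/2}+C(2)K^{-2/3}
  \le C_2K^{-1/2},
$$
where $C_2=2+C(2)$. Let $\s=\{j:\d_j=1\}$ and define $\D$ by
\eqref{weights}. The two blocks of the last inequality give
$$
\|u(\D-\id)u^*\|\le\rho,\qquad
|\s|\le(1+\rho)Kh\le(\sqrt K+C_2)^2h.
$$
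If $\sqrt{n/h}\ge2C_2$, take $\sqrt K=\sqrt{n/h}-C_2$. Then $|\s|\le n$
and $K^{-1/2}\le\sqrt{h/n}+2C_2h/n$, which yields the required estimate.
Otherwise $\s=\emptyset$ works, provided $C$ is large enough.
\end{proof}

\remark We do not know whether the exact bound \eqref{best} can be
attained by operators of the form \eqref{weights}, and we do not claim
that the exponent $2/3$ is optimal.

\subsection{Arbitrary entries}

\begin{proof}[\bf Proof of Theorem \ref{sharp} (i)]
We follow \cite{BSS}, moving the barriers along $\Sigma$ as in
\cite{CNW}; see also \cite{CDKU}. Let
$$
r=\sqrt{h/n},\qquad\a=\frac{1+r}n,\qquad\b=\frac{1-r}n,\qquad
\psi(X)=\tr(\Sigma X^{-1}).
$$
Start with $U=r(1+r)\id$ and $L=r(1-r)\id$. These satisfy
\begin{equation} \label{inv}
  U>0,\quad L>0,\qquad\psi(U)\le\frac{nr}{1+r},\qquad
  \psi(L)\le\frac{nr}{1-r}.
\end{equation}
Given any $U,L$ satisfying \eqref{inv}, put $U'=U+\a\Sigma$ and
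$L'=L-\b\Sigma$. Then $L'>0$, since $\b\psi(L)<1$. We will find $j$ and
$w>0$ such that $U'-w\,x_j\otimes x_j$ and $L'+w\,x_j\otimes x_j$ satisfy
\eqref{inv} again. By the Sherman-Morrison formula, it suffices that
$x_j\ne0$ and $a_j\le1/w\le b_j$, where
\begin{align*}
  a_j&=\frac{\|\Sigma^{1/2}U'^{-1}x_j\|^2}{\psi(U)-\psi(U')}
       +\langle U'^{-1}x_j,x_j\rangle,\\
  b_j&=\frac{\|\Sigma^{1/2}L'^{-1}x_j\|^2}{\psi(L')-\psi(L)}
       -\langle L'^{-1}x_j,x_j\rangle.
\end{align*}
As $a_j>0$ whenever $x_j\ne0$, we only need $\sum a_j\le\sum b_j$.

Let $\l_i$ and $\mu_i$ be the eigenvalues of $\Sigma U^{-1}$ and
$\Sigma L^{-1}$. Those of $\Sigma U'^{-1}$ and $\Sigma L'^{-1}$ are
$\l_i'=\l_i/(1+\a\l_i)$ and $\mu_i'=\mu_i/(1-\b\mu_i)$. Therefore
\begin{align*}
  \sum a_j&=\frac{\sum\l_i'^2}{\a\sum\l_i\l_i'}+\sum\l_i'
     \le\frac1\a+\psi(U)\le n,\\
  \sum b_j&=\frac1\b-\psi(L)+\frac{\sum\mu_i\mu_i'^2}{\sum\mu_i\mu_i'}
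     -\b\sum\mu_i\mu_i'\ge\frac1\b-\psi(L)\ge n.
\end{align*}
In the second line we used
$(\sum\mu_i\mu_i')^2\le\psi(L)\sum\mu_i\mu_i'^2$ and $\b\psi(L)<1$.

After $n$ such steps we have a diagonal operator $\D_0\ge0$ of rank at
most $n$ with
$$
(1-r)(\Sigma-r\,\id)\le u\D_0u^*\le(1+r)(\Sigma+r\,\id).
$$
For $\D=\D_0/(1+r^2)$ this reads
$$
-(r+r^2)\Sigma-(r-r^2)\id\le(1+r^2)\,u(\D-\id)u^*
  \le(r-r^2)\Sigma+(r+r^2)\id.
$$
Since $\Sigma\le\id$, we get $\|u(\D-\id)u^*\|\le2r/(1+r^2)$, which is
\eqref{best}.
\end{proof}

\subsection{Optimality} \label{s:opt}

The example is a random projection in dimension $N=Kh$, where $K\ge5$ is
a fixed integer. Up to a small error there are only $e^{O(h)}$ choices of
$\D$, while the spectral distribution for each choice is concentrated at
the rate $e^{-ch^2}$. So choosing $\D$ after seeing $u$ does not help.

Let $G$ be an $h\times N$ matrix with independent $N(0,1/h)$ entries and
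columns $g_j$. For $w\in\R^N$ and $\im z>0$ put
$$
S_w=\sum_jw_j\,g_j\otimes g_j,\qquad s_w(z)=\frac1h\tr(z-S_w)^{-1}.
$$
Let $\nu_w$ be the measure with mass $1/h$ at each point $w_j$. We use
the Marchenko-Pastur theorem in the following form \cite{SB}. If
$h\to\infty$, the vectors $w$ are not random, and $\nu_w$ tends weakly to
a measure $\nu$ of mass $K$, then $\E s_w(z)$ tends to a number $s$ with
$\im s<0$ and
\begin{equation} \label{MP}
  z=\frac1s+\int\frac{x}{1-sx}\,d\nu(x).
\end{equation}

\begin{lemma} \label{gauss}
  For all large $h$ one can fix a realization of $G$ so that

  (a) $(\sqrt K-2)^2\id\le GG^*\le(\sqrt K+2)^2\id$, and
  $\max_j\big|\|g_j\|-1\big|\to0$;

  (b) $\sum w_j^2\le2\|S_w\|_\HS^2$ for all $w\in\R^N$;

  (c) $\sup\big\{|s_w(z)-\E s_w(z)|:\sum w_j^2\le Rh\big\}\to0$ for every
  $R>0$ and every $z\in\mathbb{Q}+i\mathbb{Q}$ with $\im z>0$.
\end{lemma}

\begin{proof}[\bf Proof]
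By a diagonal argument, it suffices to prove each statement in
probability. Statement (a) is standard.

(b) Let $\zeta_j$ be the off-diagonal part of $g_j\otimes g_j$. These are
independent centered vectors with covariance $2h^{-2}\id$ in a space of
dimension $h(h-1)/2$. The diagonal entries
$\|g_j\|_2^4-\|g_j\|_4^4$ of their Gram matrix tend to $1$ uniformly.
Let $\Gamma$ be the off-diagonal part of that matrix. In the expansion of
$\E\tr\Gamma^4$, a term with four distinct indices equals the trace of
the fourth power of the covariance, so it is at most $8h^{-6}$. There are
at most $2N^3$ other nonzero terms. Each is at most
$\E\Gamma_{12}^4\le C(\E\Gamma_{12}^2)^2\le4Ch^{-4}$, by the equivalence
of moments of Gaussian polynomials. Hence $\E\tr\Gamma^4=O(1/h)$, the
Gram matrix tends to the identity in norm, and (b) follows.

(c) Fix an integer $T$. Replace by zero all $w_j$ with $|w_j|>T$. This is
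a perturbation of $S_w$ of rank at most $Rh/T^2$, and it changes $s_w(z)$
by at most $2R/(T^2\im z)$. Round the other $w_j$ to multiples of $1/T$.
This changes $s_w(z)$ by at most $\|G\|^2/(T(\im z)^2)$. Since $T$ is
arbitrary and $\E\|G\|^2$ is bounded, it remains to treat the
$(2T^2+1)^N$ vectors $w$ obtained in this way.

For each of them, $s_w(z)$ is a $Ch^{-1/2}$-Lipschitz function of $G$ in
the Hilbert-Schmidt norm on the set $\|G\|\le\sqrt K+2$, where
$C=C(K,T,z)$. Extend its real and imaginary parts to all $G$, keeping the
Lipschitz constant and the bound $1/\im z$. By (a), this changes the mean
by $o(1)$ uniformly in $w$. By Gaussian concentration, the extension
deviates from its mean by more than $t$ with probability at most
$4\exp(-ct^2h^2)$. The union bound finishes the proof.
\end{proof}

From now on $G$ is the matrix given by Lemma \ref{gauss}.

\begin{lemma} \label{limit}
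  Suppose that for infinitely many $h$ there is $w\in\R^N$ with
  $a\,\id\le S_w\le b\,\id$. Then a subsequence of $\nu_w$ tends weakly to
  a measure $\nu$ of mass $K$. For any $a'<a$ and $b'>b$ there are
  $\a,\b>0$ such that $\nu$ has compact support in $(-1/\a,1/\b)$ and
  \begin{equation} \label{edges}
    a'+\frac1\a=\int\frac{x}{1+\a x}\,d\nu(x),\qquad
    b'-\frac1\b=\int\frac{x}{1-\b x}\,d\nu(x).
  \end{equation}
\end{lemma}

\begin{proof}[\bf Proof]
By (b), the second moments of $\nu_w$ are bounded. Along a subsequence,
$\nu_w$ tends to a measure $\nu$ of mass $K$ with finite second moment,
and the spectral distribution of $S_w$ tends to a probability measure
$\mu$ on $[a,b]$. By (c) and continuity, the function
$s(z)=\int(z-x)^{-1}d\mu(x)$ satisfies \eqref{MP} for $\im z>0$. In terms
of $\omega=1/s$,
$$
z=\omega(z)+\int x\,d\nu(x)+\int\frac{x^2\,d\nu(x)}{\omega(z)-x}.
$$
Near a real point $z_0\notin[a,b]$ the function $\omega$ is analytic,
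nonzero, real on the real axis, and $\omega'(z_0)>0$. Inverting it, we see
that the Cauchy transform of $x^2d\nu(x)$ extends continuously, with real
values, to a real neighborhood of $\omega(z_0)$. By the Stieltjes
inversion formula, $\nu$ vanishes near $\omega(z_0)$. Consequently
\eqref{MP} holds at $z_0$ as well.

Put $\a=-s(a')$ and $\b=s(b')$. The function $\omega$ maps $(-\infty,a']$
onto $(-\infty,-1/\a]$ and $[b',\infty)$ onto $[1/\b,\infty)$. This gives
the statement on the support, and \eqref{edges} is \eqref{MP} at $a'$ and
$b'$.
\end{proof}

\begin{proof}[\bf Proof of Theorem \ref{sharp} (ii)]
Put $a=(1-\e)(\sqrt K-2)^2$ and $b=(1+\e)(\sqrt K+2)^2$. By the assumption
on $\e$, we can choose $K$, and then $0<a'<a$ and $b'>b$, so that
\begin{equation} \label{ratio}
  \frac{b'}{a'}<\Big(\frac{\sqrt d+1}{\sqrt d-1}\Big)^2.
\end{equation}
Let $u=G^*(GG^*)^{-1}G$. Suppose that for infinitely many $h$ there is a
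diagonal operator $\D$ with $\rank\D\le dh$ and $\|u(\D-\id)u^*\|\le\e$.
If $w$ is its diagonal, then $(1-\e)GG^*\le S_w\le(1+\e)GG^*$. So
Lemma \ref{limit} applies, and $\nu(\R\setminus\{0\})\le d$. The mass of
$\nu$ at $0$ does not affect \eqref{edges}; change it so that the total
mass is $d$.

Let $f=x/(1+\a x)$. On the support of $\nu$ we have $(\a+\b)f<1$, and
$$
\frac{x}{1-\b x}=\frac{f}{1-(\a+\b)f}
$$
is a convex function of $f$. The mean of $f$ is
$\bar f=(a'+1/\a)/d>0$. By Jensen's inequality,
$(b'-1/\b)/d\ge\bar f/(1-(\a+\b)\bar f)>0$. Passing to reciprocals gives
the middle inequality in
$$
\frac{(\sqrt d+1)^2}{b'}\le\frac{d}{b'-1/\b}+\b
  \le\frac{d}{a'+1/\a}-\a\le\frac{(\sqrt d-1)^2}{a'}.
$$
The outer ones are cases of
$\frac{(x+y)^2}{p+q}\le\frac{x^2}p+\frac{y^2}q$ for $p,q>0$.
This contradicts \eqref{ratio}.
\end{proof}

\section{Bounded Isomorphisms on Coordinate Subspaces} \label{s:iso}

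We use the one-sided invertibility theorem of \cite{SS}.

\begin{theorem} (D.~Spielman, N.~Srivastava). \label{ss}
  Let $z_1,\dots,z_L$ be vectors with $\|\sum z_i\otimes z_i\|=1$ and
  $\sum\|z_i\|^2=h'$. For every integer $1\le n<h'$, some $n$ of them
  satisfy
  $$
  \Big\|\sum a_iz_i\Big\|\ge\frac{\sqrt{h'}-\sqrt n}{\sqrt L}
    \Big(\sum|a_i|^2\Big)^{1/2}\qquad\text{for all scalars }a_i.
  $$
\end{theorem}

The plan is to pass first to $O(h)$ vectors with a bounded upper
estimate, and to check that a bounded operator restores the parameter
$h$. The sharp constant in Theorem \ref{rounding} is not needed here.

\begin{proof}[\bf Proof of Theorem \ref{rip}]
Discard the zero columns. Put $f_j=ue_j/\|ue_j\|$ and
$\pi_j=\|ue_j\|^2$, so that $\Sigma=uu^*=\sum\pi_jf_j\otimes f_j$.
Let $H_1$ be spanned by the eigenvectors of $\Sigma$ with eigenvalues at
least $1/4$, and let $H_2=H_1^\perp$. We write $f_j=(f_j',f_j'')$ and use
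block notation for this decomposition. Let $m=\dim H_1$,
$t=\tr\Sigma_{22}$ and $\bar t=\max(t,1)$. Then $1\le m\le4h$,
$\bar t\le h$ and $m+t\ge h$.

Define vectors of norm at most one in $\R\oplus(H_1\otimes H_2)$ by
$$
y_j=\Big(\frac{\|f_j''\|}{\sqrt{\bar t}},\
   \frac{f_j'\otimes f_j''}{\|f_j''\|}\Big),
$$
with $y_j=0$ if $f_j''=0$. The operator $\sum\pi_jy_j\otimes y_j$ is block
diagonal because $\Sigma_{12}=0$. Its blocks are at most $1$ and
$\Sigma_{11}\otimes\id$, so its norm is at most one.

Let $K\ge1$. Apply Theorem \ref{rounding} to
$A_j=(f_j\otimes f_j)\oplus(y_j\otimes y_j)$ and to the fractional parts
of $K\pi_j$. Here $M=1$ and $v^2\le K$. We get integers $n_j\ge0$ with
$$
\Big\|\sum(n_j-K\pi_j)A_j\Big\|\le C_2\sqrt K.
$$
Fix $K=64C_2^2$, so that the right side is $K/8$. Let
$S=\sum n_jf_j\otimes f_j$. The first block, and the first column of the
second block, give
$$
\|S-K\Sigma\|\le\frac K8,\qquad|\tr S_{22}-Kt|\le\frac{K\bar t}8,\qquad
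\|S_{12}\|_\HS^2\le\frac{K^2\bar t}{64}.
$$
In particular $\|S\|\le2K$, $\|S_{11}^{-1}\|\le8/K$, $\|S_{22}\|\le K/2$
and $\sum n_j=\tr S\le10Kh$. The Schur complement
$R=S_{22}-S_{21}S_{11}^{-1}S_{12}$ satisfies $0\le R\le\frac K2\id$.
If $t\ge1$, then also $\tr R\ge\frac78Kt-\frac18Kt\ge Kt/2$.

The operator
$$
T(x',x'')=\Big(S_{11}^{-1/2}x',\
  \sqrt{2/K}\,\big(x''-S_{21}S_{11}^{-1}x'\big)\Big)
$$
has norm bounded by an absolute constant, and
$TST^*=\id\oplus\frac2KR$ has norm one. The trace $h'$ of $TST^*$ is at
least $\lfloor h\rfloor$. Indeed, $h'\ge m+t$ if $t\ge1$, and
$h'\ge m>h-1$ if $t<1$.

Apply Theorem \ref{ss} to the vectors $Tf_j$, each repeated $n_j$ times.
The $n$ selected vectors are linearly independent, so they come from
distinct indices $j$, which form our set $\s$. The system
$(f_j)_{j\in\s}$ has lower constant at least
$$
\frac{\sqrt{\lfloor h\rfloor}-\sqrt n}{\|T\|\sqrt{10Kh}}
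  \ge c\Big(1-\frac nh\Big),
$$
since $\lfloor h\rfloor-n\ge(h-n)/2$. Its upper constant is at most
$\sqrt{2K}$, since $\sum_{j\in\s}f_j\otimes f_j\le S$.
\end{proof}

\remark The order $1-n/h$ is optimal. Take the projection $u$ of
Section \ref{s:opt} with $K=5$. By Lemma \ref{gauss} (a), its normalized
columns are uniformly equivalent to the vectors $g_j$. Let $w$ be the
indicator of any set of size $n$, where $n/h\to\gamma\in(0,1)$. By (c), the
spectral distribution of $S_w$ tends to the classical Marchenko-Pastur
law. So $S_w$ has a nonzero eigenvalue tending to $(1-\sqrt\gamma)^2$.

\remark The proofs of Theorems \ref{ss} and \ref{rip} work for complex
scalars as well. Hence Theorem \ref{rip} can replace \cite{V} Corollary 1.4
in the proof of the harmonic density theorem (\cite{V} Theorem 1.5).
For every $B\subset\T$ of positive normalized measure $|B|$ and $0<\e<1$,
it yields a set of integers $\Lambda$ of density greater than $(1-\e)|B|$
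such that
$$
c\,\e\,\|f\|_{L_2(\T)}\le\Big(\frac1{|B|}\int_B|f|^2\Big)^{1/2}
  \le C\|f\|_{L_2(\T)}
$$
whenever $\hat f$ is supported in $\Lambda$. See \cite{BV} for Riesz
sequences near the critical density in more general settings.

\section{APPENDIX. Application to Frames and Graphs}

We record two cases of Theorem \ref{rounding} with all $p_j=\frac12$.
The first is Weaver's form of the Kadison-Singer problem, where the bound
of A.~Marcus, D.~Spielman and N.~Srivastava \cite{MSS} is
$\sqrt{2\eta}+\eta$.

\begin{corollary}
  Let $x_1,\dots,x_N$ be real or complex vectors with
  $\sum x_j\otimes x_j=\id$ and $\|x_j\|^2\le\eta$. Then there is a set
  $\s$ such that
  $$
  \Big\|\sum_{j\in\s}x_j\otimes x_j-\frac12\id\Big\|
    \le\sqrt\eta+C\eta^{2/3}.
  $$
  The coefficient $1$ of $\sqrt\eta$ cannot be lowered.
\end{corollary}

\begin{proof}[\bf Proof]
For $A_j=x_j\otimes x_j$ we have $M\le\eta$ and $v^2\le\eta/4$, which gives
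the estimate.

For optimality, take $x_j=(GG^*)^{-1/2}g_j$ with $G$ as in
Lemma \ref{gauss}, so that $\eta=(1+o(1))(\sqrt K-2)^{-2}$ is admissible.
If $w\in\{-1,1\}^N$ in Lemma \ref{limit}, then $\nu$ is carried by
$\{-1,1\}$, and \eqref{edges} gives
$$
b'-a'\ge\frac1\a+\frac{K\a}{1+\a}+\frac1\b+\frac{K\b}{1+\b}
  \ge2(2\sqrt K-1).
$$
Hence $\|S_w\|\ge2\sqrt K-1-o(1)$ uniformly over all choices of signs.
The norm in the corollary is then at least
$(\sqrt K-\frac12-o(1))(\sqrt K+2)^{-2}$ for every $\s$.
Now let $h\to\infty$ and then $K\to\infty$.
\end{proof}

Y.~Bilu and N.~Linial \cite{BL} conjectured that the edges of every
$d$-regular graph can be signed so that the signed adjacency matrix has
norm at most $2\sqrt{d-1}$. This was disproved by Z.~Xu \cite{Xu} for
$d=3$, and by J.~Beiruty \cite{Be1} for every $d\ge3$. The best previous
upper bound we know of is $\sqrt{5(d-1)}$ \cite{Be2}. The conjecture is
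nevertheless true asymptotically.

\begin{corollary}
  Every finite simple graph of maximum degree $d$ has a signing whose
  signed adjacency matrix has norm at most $2\sqrt d+Cd^{1/3}$.
\end{corollary}

\begin{proof}[\bf Proof]
For an edge $j=\{a,b\}$ let $A_j=e_a\otimes e_b+e_b\otimes e_a$. Then
$|A_j|=e_a\otimes e_a+e_b\otimes e_b$, so $k=2$, $M=1$ and $v^2=d/4$.
Take the signs $2\d_j-1$.
\end{proof}

The factor $2$ is optimal here too. On a $d$-regular graph of large girth
the signs can be removed on a large ball by a diagonal conjugation, so
every signing has norm at least $2\sqrt{d-1}-o(1)$ as the girth grows.

\end{document}
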